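\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tcolorbox,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{graybox}{\begin{tcolorbox}[colback=black!8,boxrule=0pt,arc=0pt]}{\end{tcolorbox}}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\yesdist}{\mathcal{D}_{\mathsf{YES}}}
\newcommand{\nodist}{\mathcal{D}_{\mathsf{NO}}}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\poly}{poly}

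\title{Classical and Quantum Complexity of Approximate Betti Numbers:\\ A Superpolynomial Separation Without a Gap Promise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Betti numbers of a bounded-degree simplicial complex can be estimated to additive error $\eps n$ with a number of queries that depends only on $\eps$, as Elek showed. The bound that his argument gives is doubly exponential in $1/\eps$. The same task is a leading candidate for a large quantum speedup. To our knowledge, however, no superpolynomial speedup has been proved for it when nothing is promised about the spectrum of the input.

We prove such a speedup. Every randomized algorithm needs $2^{\eps^{-2+o(1)}}$ adjacency list queries to estimate the second Betti number of the clique complex of a bounded-degree graph. The same holds for the nullity of a graph of maximum degree three. In contrast, standard tools give a quantum algorithm with $2^{O(1/\eps)}$ queries on every input. In particular, for any fixed $1/2<c<1$, additive error $n/\log^c n$ takes $n^{o(1)}$ quantum queries but $n^{1/4-o(1)}$ classical ones.

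The lower bound hides a subspace in the rank of a commutator, and writes that commutator as a sparse linear system that is smaller than the fast Fourier transform would allow.
\end{abstract}

\section{Introduction}

We consider the problem of estimating the dimension of a kernel while reading little of the matrix. The \emph{nullity} $\nul(G)$ of a graph $G$ is the multiplicity of $0$ as an eigenvalue of its adjacency matrix. The \emph{Betti number} $\beta_k(G)$ is the dimension of the $k$-th rational homology group of the \emph{clique complex} of $G$, whose simplices are the cliques of $G$. It counts $k$-dimensional holes, and it is the nullity of a combinatorial Laplacian.

We work in the bounded-degree \emph{adjacency list} model \cite{GR02}. The graph has $n$ vertices and constant maximum degree, and a query $(v,i)$ reveals the $i$-th neighbor of $v$, if there is one. A quantum algorithm may ask such queries in superposition. An algorithm \emph{estimates} a parameter \emph{within $\eps n$} if, on every input, its additive error is at most $\eps n$ with probability at least $2/3$.

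\subsection{Known Bounds}

Elek \cite{Elek} proved that Betti numbers can be estimated within $\eps n$ with a number of queries independent of $n$. The reason, which goes back to L\"uck \cite{Luck}, is that a sparse integer matrix has few nonzero eigenvalues of magnitude below $2^{-O(1/\eps)}$. Separating the other nonzero eigenvalues from zero takes a polynomial of degree $2^{O(1/\eps)}$. A classical algorithm evaluates it by exploring balls of that radius, which costs $2^{2^{O(1/\eps)}}$ queries. We know of no previous lower bound that rules out $2^{O(1/\eps)}$ queries.

Lloyd, Garnerone and Zanardi \cite{LGZ} proposed additive estimation of Betti numbers as a source of exponential quantum speedups. Whether there is a superpolynomial speedup has been debated since \cite{GCD,AGSS,SL,Berry}. The running time of their algorithm depends on the smallest nonzero eigenvalue of the Laplacian, so it is usually analyzed under a \emph{gap promise}. The evidence for classical hardness has been of three kinds: conditional hardness of related spectral problems \cite{GCD}, comparisons with the best known classical algorithms \cite{Berry}, and query lower bounds for matrix functions with a prescribed polynomial approximation \cite{MS}. None of these separates quantum from classical algorithms for the problem as Elek posed it, in which every bounded-degree input is allowed.

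\subsection{Our Results}

\paragraph{A Superexponential Lower Bound:} Our main result is that the classical complexity is not $2^{O(1/\eps)}$, and that its logarithm is at least nearly quadratic in $1/\eps$.

\begin{graybox}
\begin{theorem}\label{thm:lb}
Fix $\alpha\in(0,1)$. For all sufficiently small $\eps>0$ and all $n\ge 2^{\eps^{-2}}$, every randomized algorithm that estimates $\nul(G)$ within $\eps n$ on $n$-vertex graphs of maximum degree $3$ makes at least $2^{\eps^{-2+\alpha}}$ queries. The same holds for $\beta_2(G)$ on graphs of maximum degree $\Delta_0$, where $\Delta_0$ is an absolute constant.
\end{theorem}
\end{graybox}

\paragraph{A Superpolynomial Quantum Speedup:} L\"uck's eigenvalue bound can stand in for the gap promise in the algorithm of \cite{LGZ}. This gives the following upper bound. It combines known tools and we claim no novelty for it.

\begin{graybox}
\begin{theorem}\label{thm:ub}
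For fixed $\Delta$ and $k$, a quantum algorithm can estimate $\nul(G)$ and $\beta_k(G)$ within $\eps n$ on graphs of maximum degree $\Delta$ using $2^{O(1/\eps)}$ queries.
\end{theorem}
\end{graybox}

The two bounds together answer the question above. We can state the separation in terms of $n$ alone.

\begin{graybox}
\begin{theorem}\label{thm:sep}
Fix $1/2<c<1$. Estimating $\nul(G)$ within $n/\log^c n$ on graphs of maximum degree $3$ takes $2^{O(\log^c n)}=n^{o(1)}$ quantum queries, and requires $n^{1/4-o(1)}$ randomized queries. The same holds for $\beta_2(G)$ on graphs of maximum degree $\Delta_0$.
\end{theorem}
\end{graybox}

The separation is superpolynomial but not exponential. The classical complexity now lies between $2^{\eps^{-2+o(1)}}$ and $2^{2^{O(1/\eps)}}$, and we do not close this gap. Our results concern queries to large bounded-degree graphs. They say nothing about running time for the high-dimensional homology of a small dense graph that is given explicitly.

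\subsection{Further Related Works and Implications}

\paragraph{Quantum Speedups on Bounded-Degree Graphs:} Ambainis, Childs and Liu \cite{ACL} gave polynomial speedups for testing bipartiteness and expansion, and asked whether an exponential speedup is possible in this model. Ben-David et al.\ \cite{BCG} found one for a property that they built for the purpose from welded trees, which raised the question of natural examples. Theorem~\ref{thm:sep} gives a superpolynomial speedup for a standard graph parameter.

\paragraph{Fourier Circuits Below $N\log N$:} OpenAI \cite{OAI} recently showed that the discrete Fourier transform can be computed with $O(N(\log N)^{1-10^{-13}})$ operations. According to the account in \cite{WHT}, later work of OpenAI and of Alman shows that the optimal size of a linear circuit for the Walsh--Hadamard transform is $\Theta(N\sqrt{\log N})$ when the coefficients are unrestricted. Thus the exponent $1/2$ in our Lemma~\ref{lem:circuit} is not new, and its proof may overlap with theirs. We need a version in which each coefficient is charged for its bit length, while errors of small rank and amortization are allowed. We prove that version from scratch. It uses the recursive scheme of \cite{OAI}, polynomial interpolation as in Alman and Williams \cite{AW}, and a pair of matrices due to Frankl and Wilson \cite{FW} (see also \cite{Alon}).

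\section{Our Techniques}

\subsection{The Lower Bound of Theorem~\ref{thm:lb}}

\paragraph{A first attempt, which only ties the quantum algorithm:} Let $U$ be a Walsh--Hadamard matrix of order $N=4^m$. Let $D_f$ and $D_g$ be diagonal matrices with hidden $0/1$ entries. For random $f$ and $g$, the commutator of $D_g$ and $UD_fU$ has rank $\Omega(N)$. Suppose instead that $f$ is periodic under a random subspace and $g$ is periodic under its dual. Then the commutator is zero. As in Simon's problem \cite{Simon}, a classical algorithm cannot tell the two cases apart until it queries two points of one coset, and this takes $2^{\Omega(m)}$ queries. (A subspace and its dual are hidden together in a similar way in \cite{AC}.)

The commutator is dense, but a linear circuit for it can be written as a sparse linear system with the same kernel. If the circuit has $K$ gates per coordinate, the nullity of the system changes by an $\Omega(1/K)$ fraction of its size. The fast Fourier transform has $K=\Theta(m)$, so we get a lower bound of $2^{\Omega(1/\eps)}$. That is exactly the cost of the quantum algorithm, so nothing has been separated. We need $K=o(m)$.

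\paragraph{Spending small rank to shrink the circuit:} A perturbation of $U$ of small rank does no harm, and neither does replacing $U$ by many parallel copies. With this freedom we obtain $K=m^{1/2+o(1)}$, and hence $m=\eps^{-2+o(1)}$.

Split the coordinates into $d$ blocks. Then $U=(-1)^L$, where $L$ is a sum of $d$ commuting projections, one for each block. Almost all eigenvalues of $L$ lie in a window of width about $\sqrt d$. So, up to small rank, $U$ is a polynomial in $L$ of degree about $\sqrt d$. Applying $L$ in the obvious way takes $d$ recursive calls, which would waste this saving. But a recursive call on any \emph{linear combination} of the blocks costs the same as a call on one block. We use different combinations on different parallel copies, and recover $L$ from $d^{o(1)}$ calls by an identity of commutators. Each cross term in this identity vanishes either because a rational coefficient is zero or because an inner product over $\F_2$ is zero.

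\subsection{The Algorithm of Theorem~\ref{thm:ub}}

The nonzero eigenvalues of a positive semidefinite integer matrix have product at least $1$. So only an $\eps$ fraction of them can be smaller than $2^{-O(1/\eps)}$. It is therefore enough to resolve the spectrum at that scale, and Hamiltonian simulation does so in time polynomial in the inverse scale.

\section{Preliminaries}

\paragraph{Notation:} Logarithms are to base $2$. Ranks and kernels are over $\Q$. We write $[A,B]=AB-BA$, and $e_j$ for the $j$-th unit vector.

\paragraph{The Transform:} Let $X_m=\F_2^m\times\F_2^m$ and $N=|X_m|=4^m$. For $x=(x',x'')$ and $y=(y',y'')$ put
\[
Q(x)=x'\cdot x'',\qquad \langle x,y\rangle=x'\cdot y''+x''\cdot y' .
\]
The form $\langle\cdot,\cdot\rangle$ is nondegenerate, and $Q(x+y)=Q(x)+Q(y)+\langle x,y\rangle$. The characters $\chi_{\xi,\eta}(x)=(-1)^{\xi\cdot x'+\eta\cdot x''}$, for $\xi,\eta\in\F_2^m$, form an orthogonal basis of $\Q^{X_m}$. Let $\Op[F]$ be the matrix for which each $\chi_{\xi,\eta}$ is an eigenvector with eigenvalue $F(\xi,\eta)$. Define
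\[
U_m=\Op\big[(-1)^{\xi\cdot\eta}\big],\qquad\text{so that}\qquad U_m[x,y]=2^{-m}(-1)^{Q(x+y)}.
\]
Then $U_m$ is symmetric, $U_m^2=I$, and $U_{m+m'}=U_m\otimes U_{m'}$ after reordering coordinates. Up to signs and permutations, $U_m$ is the normalized Walsh--Hadamard matrix.

\paragraph{Circuits:} A \emph{circuit} consists of inputs, a sequence of gates, and a list of outputs chosen among the inputs and gates. A gate either adds two earlier values, at cost $1$, or multiplies an earlier value by a rational $\lambda=a/b$ with $b\ge1$, at cost
\[
\ell(\lambda)=1+\lceil\log(1+|a|)\rceil+\lceil\log b\rceil.
\]
The \emph{size} of the circuit is its total cost. A \emph{circuit with switches} may also multiply a value by a hidden bit, called a \emph{label}, at cost $1$.

\begin{definition}
A square matrix $T$ of order $n_T$ is \emph{$(K,\delta,w)$-cheap} if some circuit of size at most $Kn_T2^w$ computes a matrix $\widetilde T$ with $\rank(\widetilde T-T\otimes I_{2^w})\le\delta n_T2^w$.
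\end{definition}

\paragraph{Probabilistic Tools:} We use the bounded differences inequality.

\begin{proposition}[McDiarmid \cite{McD}]\label{prop:mcd}
Let $Z$ be a function of $k$ independent random variables that changes by at most $c$ when one variable is changed. Then each of $\Pr[Z\ge\E Z+a]$ and $\Pr[Z\le \E Z-a]$ is at most $\exp(-2a^2/(kc^2))$.
\end{proposition}

\section{The Lower Bound}

This section proves the following proposition, from which we derive Theorem~\ref{thm:lb} and the lower bound of Theorem~\ref{thm:sep}.

\begin{proposition}\label{prop:main}
For all large $m$ there are $n_0(m)=2^{(2+o(1))m}$ and $\eps_0(m)=m^{-1/2-o(1)}$ with the following property. For every $n\ge n_0(m)$, a randomized algorithm that estimates $\nul(G)$ within $\eps_0(m)n$ on graphs of maximum degree $3$ makes $\Omega(2^{m/2})$ queries. The same holds for $\beta_2(G)$ on graphs of maximum degree $\Delta_0$.
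\end{proposition}

We use the next lemma, whose proof is in Section~\ref{sec:circuit}.

\begin{lemma}\label{lem:circuit}
The matrix $U_m$ is $(K,\delta,w)$-cheap with $K=m^{1/2+o(1)}$, $\delta=o(1)$ and $w=m^{o(1)}$.
\end{lemma}

\subsection{The Input Distribution}

Write $X=X_m$ and $U=U_m$. The labels are the $2N$ values of two functions $f,g:X\to\{0,1\}$. We draw them from one of two distributions.
\begin{itemize}
\item In $\nodist$, all labels are independent and uniform.
\item In $\yesdist$, we first draw a uniform $m$-dimensional subspace $V\subset X$, and let $V^\perp$ be its dual under $\langle\cdot,\cdot\rangle$. The function $f$ is constant on each coset of $V$, and $g$ is constant on each coset of $V^\perp$. All these constants are independent uniform bits.
\end{itemize}
Let $D_f$ and $D_g$ be the corresponding diagonal matrices, and put
\[
P=UD_fU,\qquad C=[D_g,P].
\]
From the entries of $U$ we get
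\begin{equation}\label{eq:entries}
P[x,y]=\frac{(-1)^{Q(x)+Q(y)}}{N}\sum_{z\in X}f(z)(-1)^{\langle x+y,z\rangle},\qquad C[x,y]=\big(g(x)-g(y)\big)P[x,y].
\end{equation}

\subsection{The Rank of the Commutator}

\begin{lemma}\label{lem:rank}
Under $\yesdist$ we always have $C=0$. Under $\nodist$ we have $\rank C\ge N/3$ with probability $1-o(1)$.
\end{lemma}
\begin{proof}
Consider $\yesdist$. If $x+y\in V^\perp$, then $g(x)=g(y)$. Otherwise there is $v\in V$ with $\langle x+y,v\rangle=1$. The substitution $z\mapsto z+v$ negates the sum in \eqref{eq:entries}, so $P[x,y]=0$. In both cases $C[x,y]=0$.

Now consider $\nodist$. For $x\ne y$, the sum in \eqref{eq:entries} has mean $0$ and variance $N/4$. Independently, $g(x)\ne g(y)$ with probability $1/2$. Hence
\[
\E\|C\|_F^2=N(N-1)\cdot\frac12\cdot\frac1{4N}=\frac{N-1}8 .
\]
Both $D_g$ and $P$ are orthogonal projections. So $C=[D_g-I/2,\,P-I/2]$ has operator norm at most $1/2$, and $\E[\rank C]\ge4\E\|C\|_F^2=(N-1)/2$. Changing one label changes $D_g$ or $P$ by a matrix of rank one, so it changes $\rank C$ by at most $2$. Proposition~\ref{prop:mcd} with $a=N/7$ completes the proof.
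\end{proof}

\subsection{The Labels Are Hard to Distinguish}

\begin{lemma}\label{lem:tv}
For any randomized algorithm that adaptively reads $T\le N$ labels, the probabilities of accepting under $\yesdist$ and under $\nodist$ differ by at most $\binom T22^{-m}$.
\end{lemma}
\begin{proof}
By averaging, we may assume that the algorithm is deterministic and reads exactly $T$ distinct labels. Each of the $2^T$ sequences of answers determines the queries, and has probability $2^{-T}$ under $\nodist$.

Fix such a sequence. Call $V$ \emph{good} if the points queried in $f$ are distinct modulo $V$ and the points queried in $g$ are distinct modulo $V^\perp$. Under $\yesdist$, conditioned on a good $V$, the sequence again has probability $2^{-T}$. Each of $V$ and $V^\perp$ is a uniform $m$-dimensional subspace, so it contains a given nonzero vector with probability $(2^m-1)/(4^m-1)\le2^{-m}$. Thus $V$ is good with probability at least $1-\binom T22^{-m}$.

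Every sequence therefore has at least $1-\binom T22^{-m}$ times as much probability under $\yesdist$ as under $\nodist$. This bounds the total variation distance as claimed.
\end{proof}

\subsection{From Circuits to Graphs}

In this subsection $\sigma$ denotes the vector of labels.

\begin{claim}\label{clm:system}
Let a circuit with switches compute $C_\sigma$. Suppose that its size, its number of inputs and its number of outputs are all at most $Z$. Then there is a $0/1$ matrix $A_\sigma$ such that:
\begin{enumerate}
\item $\dim\ker A_\sigma=\dim\ker C_\sigma$.
\item The numbers $n_{\rm eq}$ of rows and $n_{\rm var}$ of columns are $O(Z)$ and do not depend on $\sigma$.
\item Each entry is identically $0$, identically $1$, or equal to one label. Each row and each column has at most three entries that are not identically $0$. Each row has an entry that is identically $1$.
\end{enumerate}
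\end{claim}
\begin{proof}
We take a variable for each input and gate, and add equations that force the gates to have their correct values. Below, $\bar u$ always denotes a fresh variable together with the equation $u+\bar u=0$.

An addition $v=u+u'$ becomes $v+\bar u+\bar u'=0$. A switch $v=\sigma_iu$ becomes $v+\sigma_i\bar u=0$. Multiplication by $0$ becomes $v=0$. Multiplication by a nonzero integer $a$ is done with $O(\ell(a))$ additions and negations, by repeated doubling. To divide $u$ by an integer $b\ge2$, take a fresh variable $v$, compute a variable $v'=bv$ by repeated doubling, and impose $v'+\bar u=0$.

Each assignment to the inputs extends in exactly one way to a solution of these equations. Now add the equation $o=0$ for each output $o$. The solution space becomes isomorphic to $\ker C_\sigma$. There are $O(Z)$ equations, each with at most three distinct variables.

Finally, suppose that a variable occurs in $k>3$ equations, counting switches as occurrences. Replace it by $x_1,y_1,x_2,\dots,y_{k-1},x_k$, add the equations $x_i+y_i=0$ and $y_i+x_{i+1}=0$, and use $x_i$ for the $i$-th occurrence. This preserves the dimension of the solution space and adds $O(Z)$ variables and equations in total.
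\end{proof}

\begin{lemma}\label{lem:graphs}
In the setting of Claim~\ref{clm:system}, there are graphs $G_\sigma$ and $G'_\sigma$ on a fixed set of $O(Z)$ vertices, with maximum degrees at most $3$ and $\Delta_0$ respectively, such that
\[
\nul(G_\sigma)=c_0+2\dim\ker C_\sigma,\qquad \beta_2(G'_\sigma)=c_0'+\dim\ker C_\sigma .
\]
Here $c_0$ and $c_0'$ do not depend on $\sigma$. An adjacency list query to either graph can be answered by reading $O(1)$ labels.
\end{lemma}
\begin{proof}
Let $G_\sigma$ be the bipartite graph with biadjacency matrix $A=A_\sigma$. Its nullity is
\[
n_{\rm eq}+n_{\rm var}-2\rank A=n_{\rm eq}-n_{\rm var}+2\dim\ker A .
\]
The neighbors of a vertex depend on at most three labels. Adding a fixed number of isolated vertices only changes $c_0$.

For $G'_\sigma$ we build a two-dimensional complex. Each column $j$ gets its own oriented cycle $\kappa_j$ with three edges and no interior. For $k=1,2,3$, fix an oriented triangulated sphere with $k$ holes. We choose it so that each boundary circle has three edges, and so that every simplex whose vertices all lie on the boundary is contained in the boundary. (Remove $k$ disjoint triangles from a triangulated sphere and attach a collar to each hole.) For a row $i$ with $k$ ones, take a copy of the sphere with $k$ holes. Glue its boundary circles to the cycles $\kappa_j$ with $A_{ij}=1$, preserving orientation.

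The result is a simplicial complex of bounded degree. Each interior edge of a surface lies in exactly two triangles. So on the $i$-th surface, any $2$-cycle is a multiple $y_i$ of the sum of its oriented triangles. The boundary of such a chain is $\sum_j(A^{\mathsf T}y)_j\kappa_j$. There are no $3$-simplices, so the second Betti number is
\[
\dim\ker A^{\mathsf T}=n_{\rm eq}-n_{\rm var}+\dim\ker A .
\]

Let $G'_\sigma$ be the $1$-skeleton of the barycentric subdivision of this complex. A barycentric subdivision is the clique complex of its $1$-skeleton, and has the same homology as the original complex. Its degree is bounded by an absolute constant $\Delta_0$. We reserve a constant number of vertex names for each row and column, and leave unused names isolated, which does not affect $\beta_2$. The neighbors of any name then depend on the labels in at most three rows.
\end{proof}

\subsection{Putting It Together}

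\begin{proof}[Proof of Proposition~\ref{prop:main}]
Take $K,\delta,w$ and the matrix $\widetilde U$ from Lemma~\ref{lem:circuit}. Assume that $m$ is large enough that $\delta\le1/96$. Put $N'=N2^w$, $\widetilde D_f=D_f\otimes I_{2^w}$ and $\widetilde D_g=D_g\otimes I_{2^w}$, and define
\[
\widetilde C=\widetilde D_g\widetilde U\widetilde D_f\widetilde U-\widetilde U\widetilde D_f\widetilde U\widetilde D_g .
\]
This matrix has a circuit with switches of size $O(KN')$. Replacing the four occurrences of $\widetilde U$ one at a time shows that $\rank(\widetilde C-C\otimes I_{2^w})\le4\delta N'$. By Lemma~\ref{lem:rank}:
\begin{itemize}
\item under $\yesdist$, we have $\dim\ker\widetilde C\ge N'-N'/24$;
\item under $\nodist$, with probability $1-o(1)$, we have $\dim\ker\widetilde C\le N'-N'/3+N'/24$.
\end{itemize}
These two bounds differ by $N'/4$.

Apply Lemma~\ref{lem:graphs} to $\widetilde C$. We get graphs on $n_0=\Theta(KN')=2^{(2+o(1))m}$ vertices. For $n\ge n_0$, take $\lfloor n/n_0\rfloor\ge n/(2n_0)$ disjoint copies with the same labels, and add isolated vertices to reach $n$ vertices. Both parameters are additive over disjoint unions. So the values in the two cases lie on opposite sides of a fixed interval of length at least $N'n/(8n_0)$. Set
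\[
\eps_0=\frac{N'}{20n_0}=\Theta(1/K)=m^{-1/2-o(1)} .
\]
An estimate within $\eps_0n$ then tells the two cases apart.

An estimator with $q$ queries thus yields an algorithm that reads $O(q)$ labels, accepts $\yesdist$ with probability at least $2/3$, and accepts $\nodist$ with probability at most $1/3+o(1)$. Lemma~\ref{lem:tv} gives $q=\Omega(2^{m/2})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Take $m=\lceil3\eps^{-2+\alpha}\rceil$. For small $\eps$ we have $\eps_0(m)=\eps^{1-\alpha/2+o(1)}\ge\eps$ and $n_0(m)\le2^{\eps^{-2}}$. The bound $\Omega(2^{m/2})$ of Proposition~\ref{prop:main} exceeds $2^{\eps^{-2+\alpha}}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
The quantum bound is Theorem~\ref{thm:ub}. For the classical bound, take the largest $m$ with $n_0(m)\le n$, so that $m=(1/2-o(1))\log n$. Since $c>1/2$, we have $\eps_0(m)\ge\log^{-c}n$ for large $n$. Proposition~\ref{prop:main} gives $\Omega(2^{m/2})=n^{1/4-o(1)}$.
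\end{proof}

\section{A Small Circuit for the Transform: Proof of Lemma~\ref{lem:circuit}}\label{sec:circuit}

We begin with the closure properties of cheap matrices.

\begin{observation}\label{obs:closure}
The following hold.
\begin{enumerate}
\item A $(K,\delta,w)$-cheap matrix stays cheap if $K$, $\delta$ or $w$ is increased. It stays $(K,\delta,w)$-cheap if we permute its rows and columns or tensor it with an identity matrix.
\item A block diagonal matrix with $(K,\delta,w)$-cheap blocks is $(K,\delta,w)$-cheap.
\item If $T_i$ is $(K_i,\delta_i,w)$-cheap for $i=1,2$, then $T_1T_2$ and $T_1+T_2$ are $(K_1+K_2+1,\delta_1+\delta_2,w)$-cheap. Also, $\lambda T_1$ is $(K_1+\ell(\lambda),\delta_1,w)$-cheap.
\item Identity matrices are $(0,0,0)$-cheap, and signed permutation matrices are $(2,0,0)$-cheap.
\item If $T\otimes I_{2^a}$ is $(K,\delta,w)$-cheap, then $T$ is $(K,\delta,w+a)$-cheap.
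\end{enumerate}
\end{observation}
\begin{proof}
Run the circuits side by side or one after another. For the error of a product, use $\widetilde A\widetilde B-AB=(\widetilde A-A)\widetilde B+A(\widetilde B-B)$.
\end{proof}

\subsection{Two Matrices of Low Rank}

Throughout this section $s$ is a sufficiently large power of two. Put $t=s^2$ and $d=2^t$, and identify $[d]$ with $\{0,1\}^t$. Let $\cS$ be the family of subsets of $[t]$ of size at most $s$, and let
\[
h=|\cS|\le(t+1)^s=2^{O(s\log s)} .
\]
For $j\in\{0,1\}^t$ and $S\in\cS$, write $j^S=\prod_{i\in S}j_i$. Let $\theta=s!\,s^s$. The next claim is the Frankl--Wilson construction \cite{FW} in the form that we need.

\begin{claim}\label{clm:fw}
There are integers $c_S(k)$ with $|c_S(k)|\le(2t)^s$, and vectors $u_k,v_j\in\F_2^{\cS}$, such that the matrices
\[
H_{kj}=\sum_{S\in\cS}c_S(k)\,j^S\in\mathbb Z,\qquad B_{kj}=u_k\cdot v_j\in\F_2
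\]
satisfy the following. For all $j$, we have $H_{jj}=\theta$ and $B_{jj}=1$. For all $k\ne j$, we have $H_{kj}=0$ or $B_{kj}=0$.
\end{claim}
\begin{proof}
Let $\rho$ be the Hamming distance between $k$ and $j$. Define
\[
H_{kj}=\prod_{l=1}^s(ls-\rho),\qquad B_{kj}=\sum_{i=0}^{s-1}\binom\rho i\bmod2 .
\]
For fixed $k$ we have $\rho=|k|+\sum_i(1-2k_i)j_i$. So each factor of $H_{kj}$ is an affine function of $j$ whose coefficients have absolute values summing to at most $2t$. Expanding and using $j_i^2=j_i$ gives the integers $c_S(k)$. We have $H_{jj}=\theta$. Since $\rho\le s^2$, we have $H_{kj}=0$ whenever $\rho$ is a nonzero multiple of $s$.

By Lucas' theorem, $\binom\rho i\equiv\binom{\rho\bmod s}i\pmod2$ for $i<s$. Hence $B_{kj}\equiv2^{\rho\bmod s}$, which is odd exactly when $s$ divides $\rho$. Finally, $\binom\rho i\equiv\sum_{|S|=i}\prod_{l\in S}(k_l+j_l)\pmod2$. So $B_{kj}$ is a polynomial over $\F_2$ of degree less than $s$ in $j$. Let $u_k$ be its vector of coefficients and let $v_j=(j^S)_{S\in\cS}$.
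\end{proof}

\subsection{Summing Over the Blocks With Few Calls}

Fix $r\ge1$ and work on $X=X_{dr}$. Split $\xi$ and $\eta$ into blocks $\xi_1,\dots,\xi_d$ and $\eta_1,\dots,\eta_d$ in $\F_2^r$. Let $M=M(\xi,\eta)$ be the $d\times d$ matrix over $\F_2$ with $M_{kj}=\xi_k\cdot\eta_j$. Let $n_j\in\{0,1\}$ be $M_{jj}$ viewed as an integer, and put
\[
L=\Op\Big[\sum_jn_j\Big].
\]
Then $U_{dr}=\Op[(-1)^{\sum_jn_j}]$.

We say that a matrix has \emph{price $(c,e)$} if it is $(cK+e,\,c\delta,\,w)$-cheap whenever $U_r$ is $(K,\delta,w)$-cheap. Think of $c$ as the number of recursive calls and of $e$ as the remaining work. By Observation~\ref{obs:closure}, prices add under sums and products, with an extra $1$ in the second coordinate.

\begin{claim}\label{clm:call}
For all $a,b\in\F_2^d$, the matrix $U^{a,b}=\Op[(-1)^{a^{\mathsf T}Mb}]$ has price $(1,0)$.
\end{claim}
\begin{proof}
If $a=0$ or $b=0$, it is the identity. Otherwise there is an invertible linear map $\Lambda:(\xi,\eta)\mapsto(\xi',\eta')$ with $\xi'_1=\sum_ka_k\xi_k$ and $\eta'_1=\sum_jb_j\eta_j$. Then $a^{\mathsf T}Mb=\xi'_1\cdot\eta'_1$. Since $\chi_{\xi,\eta}(\Lambda^{\mathsf T}x)=\chi_{\xi',\eta'}(x)$, the permutation $\Lambda^{\mathsf T}$ of $X$ conjugates $U^{a,b}$ to $U_r\otimes I$.
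\end{proof}

We index parallel copies by the set $\mathcal A$ of pairs $(z,W)$, where $z\in\F_2^d$ and $W\in\F_2^{d\times\cS}$. Thus $|\mathcal A|=2^{d(h+1)}$.

\begin{lemma}\label{lem:sum}
The matrix $L\otimes I_{\mathcal A}$ has price $(64h^3,\;O(h^2ds^2))$.
\end{lemma}
\begin{proof}
Every operator in this proof preserves each of the subspaces $\chi_{\xi,\eta}\otimes\Q^{\mathcal A}$. So we may define the operators, and verify identities between them, on one such subspace. There $M$ and the $n_j$ are constants, and we write $|z,W\rangle$ for the basis vectors. Define
\begin{align*}
O_k|z,W\rangle&=(-1)^{e_k^{\mathsf T}MWu_k}\,|z,W\rangle,\\
R_j|z,W\rangle&=|z,W+e_jv_j^{\mathsf T}\rangle,\\
\gamma_j|z,W\rangle&=(-1)^{z_1+\dots+z_{j-1}}\,|z+e_j,W\rangle .
\end{align*}
All of them are involutions. The $R_j$ and $\gamma_j$ do not involve $M$, so they are signed permutation matrices on the whole space. The $O_k$ commute with each other, and so do the $R_j$. Distinct $\gamma_j$ anticommute, and each $\gamma_j$ commutes with all $O_k$ and $R_k$. Finally,
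\begin{equation}\label{eq:comm}
R_jO_kR_j=(-1)^{M_{kj}B_{kj}}\,O_k .
\end{equation}

\paragraph{Step 1: products of the $O_k$.} Let $\Pi$ multiply $|z,W\rangle$ by $(-1)^{\sum_kz_ke_k^{\mathsf T}MWu_k}$. Let $W_S$ be the column of $W$ indexed by $S$, and let $a_S(z)=\sum_kz_ku_{k,S}\,e_k$. The exponent equals $\sum_{S\in\cS}a_S(z)^{\mathsf T}MW_S$. So $\Pi$ is a product of $h$ matrices. The one indexed by $S$ is block diagonal, and its block at $(z,W)$ is $U^{a_S(z),W_S}$. By Claim~\ref{clm:call}, $\Pi$ has price $(h,h)$. Flipping $z_l$ changes the exponent by $e_l^{\mathsf T}MWu_l$, so
\[
\Pi\gamma_l\Pi=O_l\gamma_l .
\]

\paragraph{Step 2: sums of the $O_k$.} For $S\in\cS$ put
\[
\Phi_S=\sum_kc_S(k)O_k,\qquad \Gamma_S=\sum_kc_S(k)\gamma_k,\qquad \Gamma=\sum_l\gamma_l .
\]
Since $\gamma_k\gamma_l+\gamma_l\gamma_k$ is $2I$ for $k=l$ and is $0$ otherwise,
\[
\Gamma_S\,\Pi\Gamma\Pi+\Pi\Gamma\Pi\,\Gamma_S=\sum_{k,l}c_S(k)\,O_l\,(\gamma_k\gamma_l+\gamma_l\gamma_k)=2\Phi_S .
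\]
Each of $\Gamma_S$ and $\Gamma$ is a sum of $d$ signed permutation matrices with coefficients of $O(s^2)$ bits. Also $h\le d$. Hence $\Phi_S$ has price $(4h,O(ds^2))$.

\paragraph{Step 3: isolating the diagonal of $M$.} Put $\varphi_j=\sum_Sj^S\Phi_S=\sum_kH_{kj}O_k$. By \eqref{eq:comm},
\[
[\varphi_j,R_j]=(\varphi_j-R_j\varphi_jR_j)R_j=\sum_kH_{kj}\big(1-(-1)^{M_{kj}B_{kj}}\big)O_kR_j=2\theta\,n_j\,O_jR_j .
\]
The last equality holds because, by Claim~\ref{clm:fw}, every term with $k\ne j$ vanishes. Since $\varphi_j$ commutes with $O_j$, applying this twice gives
\[
[\varphi_j,[\varphi_j,R_j]]=4\theta^2\,n_j\,R_j .
\]
Now let $\Gamma_{S,S'}=\sum_jj^Sj^{S'}\gamma_jR_j$, which has price $(0,O(d))$. The $\gamma_j$ commute with the $\Phi_S$, so bilinearity gives
\[
\Psi:=\frac1{4\theta^2}\sum_{S,S'\in\cS}\big[\Phi_S,[\Phi_{S'},\Gamma_{S,S'}]\big]=\frac1{4\theta^2}\sum_j\gamma_j\,[\varphi_j,[\varphi_j,R_j]]=\sum_jn_j\,\gamma_jR_j .
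\]
Each of the $h^2$ double commutators expands into four products, and each product has two factors of the form $\Phi_S$. So $\Psi$ has price $(32h^3,O(h^2ds^2))$.

\paragraph{Step 4: squaring.} The operators $\gamma_jR_j$ are pairwise anticommuting involutions, and $n_j^2=n_j$. Therefore $\Psi^2=\sum_jn_j$ on each subspace. That is, $\Psi^2=L\otimes I_{\mathcal A}$, and the lemma follows.
\end{proof}

\subsection{One Level of the Recursion}

Let $\mu=128s^2h^3\sqrt d$.

\begin{lemma}\label{lem:step}
If $U_r$ is $(K,\delta,w)$-cheap, then $U_{dr}$ is $\big(\mu K+d^2,\;\mu\delta+2e^{-2s^4},\;w+d(h+1)\big)$-cheap.
\end{lemma}
\begin{proof}
For uniform $(\xi,\eta)$ the bits $n_1,\dots,n_d$ are independent. Let $\nu$ be the mean of their sum and let $\tau=s^2\sqrt d$, which is an integer. By Proposition~\ref{prop:mcd}, the sum is within $\tau$ of $\nu$ except with probability at most $2e^{-2s^4}$. Put $x_0=\lceil\nu-\tau\rceil$ and $D=2\tau$, and define
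\[
p(x)=(-1)^{x_0}\sum_{i=0}^D(-2)^i\binom{x-x_0}i .
\]
By the binomial theorem, $p(x)=(-1)^x$ for every integer $x\in[x_0,x_0+D]$. Hence
\begin{equation}\label{eq:approx}
\rank\big(p(L)-U_{dr}\big)\le2e^{-2s^4}|X| .
\end{equation}
We can evaluate $p(L)=(-1)^{x_0}P_0$ by Horner's rule:
\[
P_D=I,\qquad P_{i-1}=I-\frac2i\big(L-(x_0+i-1)I\big)P_i .
\]
This uses $L$ exactly $D$ times, and all its scalars have $O(s^2)$ bits. By Lemma~\ref{lem:sum}, $p(L)\otimes I_{\mathcal A}$ has price $(64h^3D,\,O(Dh^2ds^2))$. The first coordinate is $\mu$. The second is $d^{3/2}2^{O(s\log s)}$, which is at most $d^2$ for large $s$. The lemma follows from \eqref{eq:approx} and the last part of Observation~\ref{obs:closure}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:circuit}]
Let $s$ be the largest power of two with $s^3\le\log m$. Then $\log m<8s^3$. Put $k=\lfloor\log_dm\rfloor$, so that $k<8s$.

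The matrix $U_1$ has order $4$ and entries $\pm1/2$, so it is $(d^2,0,0)$-cheap. By Lemma~\ref{lem:step} and induction, for every $i\le k$ the matrix $U_{d^i}$ is
\[
\big(2\mu^kd^2,\;\;2\mu^ke^{-2s^4},\;\;kd(h+1)\big)\text{-cheap}.
\]
Moreover,
\[
\mu^k=(128s^2h^3)^k\,d^{k/2}\le2^{O(s^2\log s)}\sqrt m .
\]
Writing $m$ in base $d$ expresses it as a sum of at most $(k+1)d=2^{O(s^2)}$ powers $d^i$ with $i\le k$. So $U_m$ is a product of that many matrices of the form $U_{d^i}\otimes I$, up to reordering of coordinates. By Observation~\ref{obs:closure}, $U_m$ is $(K,\delta,w)$-cheap with
\[
K=2^{O(s^2\log s)}\sqrt m,\qquad\delta=2^{O(s^3)}e^{-2s^4},\qquad w=2^{O(s^2)} .
\]
Since $s^3=\Theta(\log m)$, these are $m^{1/2+o(1)}$, $o(1)$ and $m^{o(1)}$.
\end{proof}

\section{The Quantum Algorithm}

In this section we prove Theorem~\ref{thm:ub}. We need two known facts.

\begin{lemma}[L\"uck \cite{Luck}]\label{lem:luck}
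Let $B$ be a positive semidefinite integer matrix of order $n'$ with $\|B\|\le\Lambda$, where $\Lambda\ge2$. For $0<\lambda<1$, at most $n'\log\Lambda/\log(1/\lambda)$ of its eigenvalues lie in $(0,\lambda]$.
\end{lemma}
\begin{proof}
Up to sign, the product of the nonzero eigenvalues is a coefficient of the characteristic polynomial, so it is at least $1$. If $k$ eigenvalues lie in $(0,\lambda]$, this product is at most $\lambda^k\Lambda^{n'}$.
\end{proof}

\begin{proposition}[Sparse Hamiltonian simulation \cite{BACS}]\label{prop:sim}
Let $H$ be a Hermitian matrix with $O(1)$ nonzero entries per row, each of magnitude $O(1)$. Suppose that an oracle returns the positions and values of the nonzero entries of a given row. For real $\tau$ and $\eta\in(0,1)$, the unitary $e^{i\tau H}$ can be implemented to error $\eta$ with $\poly(1+|\tau|,1/\eta)$ oracle calls, possibly times a factor $O(\log^*)$ of the dimension. This factor is absent in the later algorithm of \cite{BCK}.
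\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:ub}]
We first express each parameter as $\dim\ker B$ for a suitable matrix $B$. For the nullity, let $B$ be the square of the adjacency matrix. For $\beta_k$, let $B$ be the Laplacian $\partial_k^{\mathsf T}\partial_k+\partial_{k+1}\partial_{k+1}^{\mathsf T}$, whose kernel has dimension $\beta_k$. We index a $k$-simplex by its smallest vertex and the positions of its other vertices in the adjacency list of that vertex. On indices that name no simplex, we extend $B$ by the identity.

In both cases $B$ is a positive semidefinite integer matrix of order $n'=O(n)$. Its norm is at most a constant $\Lambda\ge2$. Each row has $O(1)$ nonzero entries, which can be computed with $O(1)$ queries. It suffices to estimate $\dim\ker B/n'$ within $\eps'=\eps n/n'$.

Put $\lambda=\Lambda^{-4/\eps'}$ and $T=\lceil2\pi\Lambda/(\lambda\sqrt{\eps'})\rceil$. Draw $a,b\in\{0,\dots,T-1\}$ and $v\in[n']$ uniformly and independently. Run the Hadamard test for $e^{i(a-b)B/\Lambda}$ on the state $|v\rangle$. Its outcome is $\pm1$, with mean
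\[
\frac1{n'}\sum_{\omega}\bigg|\frac1T\sum_{a=0}^{T-1}e^{ia\omega/\Lambda}\bigg|^2 ,
\]
where $\omega$ ranges over the eigenvalues of $B$ with multiplicity.

Each term lies in $[0,1]$, and equals $1$ if $\omega=0$. If $\lambda<\omega\le\Lambda$, the term is at most $(T\sin(\omega/2\Lambda))^{-2}\le(\pi\Lambda/(T\lambda))^2\le\eps'/4$. By Lemma~\ref{lem:luck}, at most $\eps'n'/4$ eigenvalues lie in $(0,\lambda]$. So the mean is within $\eps'/2$ of $\dim\ker B/n'$.

The controlled unitary in the test is generated by the sparse matrix $|1\rangle\langle1|\otimes B$. We implement it by Proposition~\ref{prop:sim}, in the form of \cite{BCK}, accurately enough that the mean moves by at most $\eps'/4$. Averaging $O(1/\eps'^2)$ repetitions gives the required estimate with probability at least $2/3$. The total number of queries is $\poly(T,1/\eps')=2^{O(1/\eps)}$.
\end{proof}

\end{document}
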